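\documentclass{amsart}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumitem}
\setlist[enumerate,1]{label=\textup{(\arabic*)}}
\usepackage{hyperref}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Question}[Theorem]{Question}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\gr}{gr}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Oo}{\mathcal{O}_o}
\newcommand{\m}{\mathfrak{m}}

\begin{document}

\title[Green functions for superattracting germs]{The existence of Green functions for superattracting germs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ be a superattracting holomorphic germ at the origin of $\C^n$, none of whose iterates vanishes identically, and let $c$ be its asymptotic attraction rate. We construct a plurisubharmonic function $G\not\equiv-\infty$ with $G\circ f=cG$, and deduce that $\log|f^k(z)|$ is comparable to $-c^k$ for all $z$ outside a pluripolar set. Favre and Jonsson proved this for dominant germs in dimension two.

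The proof uses no normal forms. We solve a valuative interpolation problem with infinitely many data by a single quasimonomial valuation. The initial forms of the iterates then obey an exact algebraic recursion, which bounds their size from below.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\Oo$ be the local ring of holomorphic germs at the origin $o\in\C^n$, with maximal ideal $\m$ and vanishing order $\ord$. For a holomorphic germ $f\colon(\C^n,o)\to(\C^n,o)$ with iterates $f^k$, put $c(f)\coloneqq\min_i\ord(z_i\circ f)$. Since $c(f^{j+k})\ge c(f^j)c(f^k)$, the \emph{asymptotic attraction rate}
\[
c_\infty(f)\coloneqq\lim_{k\to+\infty}c(f^k)^{1/k}=\sup_{k\ge1}c(f^k)^{1/k}
\]
is well defined. We have $c_\infty(f)>1$ exactly when $df(o)$ is nilpotent, and then $f$ is called \emph{superattracting}. The germ is \emph{dominant} if its Jacobian determinant is not identically zero.

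The number $c_\infty(f)$ records only which Taylor coefficients of the iterates vanish. Favre and Jonsson \cite{FJ07} asked in what sense it governs actual orbits. In precise form:

\begin{Question}\label{q:1}
Let $f$ be a dominant superattracting germ in $\C^n$ and $c=c_\infty(f)$. Is $\log|f^k(z)|$ comparable to $-c^k$ for most $z$ near $o$? Is there a plurisubharmonic function $G\not\equiv-\infty$, with positive Lelong number at $o$, such that $G\circ f=cG$?
\end{Question}

For $n=1$ the answer is given by B\"ottcher's theorem. Hubbard--Papadopol \cite{HP94} constructed $G$ for a class of germs with $c(f^k)=c(f)^k$, and Sibony \cite{Sib99} treated homogeneous lifts of rational maps. Normal forms are available in higher dimension for certain quasihomogeneous germs \cite{BEK12} and rigid germs \cite{Rug13}.

For $n=2$, Favre--Jonsson \cite[Theorem B]{FJ07} answered Question \ref{q:1} affirmatively. They find a fixed point of $f$ in the valuative tree, make $f$ rigid at an infinitely near point, and apply the classification of rigid germs \cite{Fav00}. Their work on the sequence $c(f^k)$ has been refined and extended, always in dimension two \cite{GR14,GR21,Att26}; see also the open problems in \cite[Section 3.1]{Aba11}. To our knowledge, Question \ref{q:1} has remained open for every $n\ge3$, where the valuation space is not a tree.

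In this article we answer Question \ref{q:1} in all dimensions, by solving a valuative interpolation problem of the kind studied by Bao--Guan--Mi--Yuan \cite{BGMY}. Dominance will not be needed.

\subsection{Green functions}

\

Throughout the paper, $f$ is a superattracting germ such that $f^k\not\equiv0$ for all $k$, and $c\coloneqq c_\infty(f)$. We choose linear coordinates in which $f$ is holomorphic on the unit ball $B$ and satisfies $|f(z)|\le|z|/2$ there.

\begin{Theorem}\label{thm:green}
The number $c$ is finite, and there is a plurisubharmonic function $\varphi$ on $B$ with the following properties:
\begin{enumerate}
\item $c^{n-1}\log|z|\le\varphi\le\log|z|$ and $\varphi\circ f\le c\varphi$;
\item the sequence $c^{-k}\varphi\circ f^k$ decreases to a plurisubharmonic function $G\not\equiv-\infty$, and $G\circ f=cG$.
\end{enumerate}
\end{Theorem}

The function $G$ controls every orbit.

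\begin{Corollary}\label{c:orbits}
For all $z\in B$ and $k\ge0$,
\[
c^kG(z)\le\log|f^k(z)|\le c^{k+1-n}\log|z|,
\]
and $\limsup_k c^{-k}\log|f^k(z)|\le c^{1-n}G(z)$. Thus $c^{-k}\log|f^k(z)|$ tends to $-\infty$ on the pluripolar set $\{G=-\infty\}$, and stays between two negative constants at every other point.
\end{Corollary}

For dominant germs we get a Green function that involves no choices. A star denotes upper semicontinuous regularization.

\begin{Corollary}\label{c:canonical}
Assume that $f$ is dominant, and put
\[
G_f\coloneqq\Big(\limsup_{k\to+\infty}c^{-k}\log|f^k|\Big)^*.
\]
\begin{enumerate}
\item $G_f$ is plurisubharmonic, $G\le G_f\le c^{1-n}G$ and $G_f\circ f=cG_f$. Its germ at $o$ is independent of the holomorphic coordinates.
\item Let $u\not\equiv-\infty$ be plurisubharmonic near $o$, with Lelong number $\tau>0$ at $o$, and suppose that $u\circ f\ge\lambda u$ for some $\lambda>0$. Then $\lambda\ge c$. If $\lambda=c$, then $u\le\tau G_f$ near $o$.
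\end{enumerate}
\end{Corollary}

\begin{Example}
Let $f(z)=(z_2,\ldots,z_n,z_1^d)$ with $n,d\ge2$. Then $f^n(z)=(z_1^d,\ldots,z_n^d)$, so $c=d^{1/n}$, while $c(f^{n-1})=1$. Hence the exponent $k+1-n$ in Corollary \ref{c:orbits} is optimal. The sequence $c^{-k}\log|f^k|$ has different limits along $k\equiv0$ and $k\equiv n-1 \pmod n$, so $\varphi$ cannot be replaced by $\log|z|$ in Theorem \ref{thm:green}.
\end{Example}

\subsection{Valuative interpolation along an orbit}

\

The main difficulty in Theorem \ref{thm:green} is to show that $G\not\equiv-\infty$. We obtain this from a statement about the decay of an arbitrary holomorphic function along the orbits of $f$. A valuation is \emph{quasimonomial} if it is monomial in local coordinates on some smooth birational model, and \emph{centered} if it is positive on $\m$.

\begin{Theorem}\label{thm:interpolation}
For $g\in\m$, the following three statements are equivalent:
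\begin{enumerate}
\item $\liminf_k c^{-k}\ord(g\circ f^k)<+\infty$;
\item there are a centered quasimonomial valuation $w$ and a number $a>0$ such that $w(g\circ f^k)=ac^k$ for every $k\ge0$;
\item for every sufficiently small ball $B'$ centered at $o$, there is $C>0$ such that $\sup_{B'}|g\circ f^k|\ge e^{-Cc^k}$ for every $k\ge0$.
\end{enumerate}
The germs $g\in\m$ for which these statements fail form a prime ideal different from $\m$. In particular, they hold for at least one coordinate function.
\end{Theorem}

\begin{Corollary}\label{c:area}
Let $g$ satisfy the statements of Theorem \ref{thm:interpolation}, and let $B'$ be a small ball centered at $o$. Then the sequence $c^{-k}\log|g\circ f^k|$ is relatively compact in $L^1_{\mathrm{loc}}(B')$. The divisor of $g\circ f^k$ has area $O(c^k)$ in each compact subset of $B'$, and multiplicity at least $c^{k+1-n}$ at $o$.
\end{Corollary}

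Orders of vanishing alone do not give lower bounds, because of small divisors. The next example is of the type studied in \cite{Fav98}.

\begin{Example}\label{ex:liouville}
Let $f(x,y)=(qx(x-y),\,y(x-y))$, where $|q|=1$ and $q$ is not a root of unity. Then $c=2$, and $t\mapsto f^k(qt,t)$ vanishes to order exactly $2^k$. However,
\[
2^{-k}\log|f^k(qt,t)|=\log|t|+\sum_{j=1}^k2^{-j}\log|q^j-1|+o(1),
\]
which tends to $-\infty$ for suitable $q$.
\end{Example}

We now describe the method and related results. In \cite[Theorem 1.2]{BGMY}, a valuation with prescribed values on finitely many germs is found in two stages. One first takes a limit of uniformly tame valuations that satisfy one-sided inequalities, and then a reverse estimate turns the inequalities into equalities. That paper also shows that a centered valuation of finite log discrepancy comes from a tame maximal weight \cite[Theorem 1.11]{BGMY}. Finite interpolation problems that are solvable have quasimonomial solutions \cite[Lemma A.1]{BGMY}, whereas infinite ones need not \cite[Proposition A.9]{BGMY}.

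Our argument has two similar stages, for the infinite set of data $g\circ f^k\mapsto ac^k$. We first construct a valuation $\mu$ of finite log discrepancy with $\mu(g\circ f)\ge c\mu(g)$ for all $g$. Its weight is the function $\varphi$. Tameness of $\mu$ reduces the infinitely many interpolation conditions to finitely many, and this yields the quasimonomial valuation $w$. The initial forms of the germs $g\circ f^k$ are then polynomials of degree $O(c^k)$ on one affine variety, and one algebraic correspondence carries each of them to the next. A Bernstein--Walsh inequality shows that they cannot all be as small as in Example \ref{ex:liouville}.

\section{Preliminaries}

\subsection{Semivaluations and initial forms}

A \emph{semivaluation} on a $\C$-algebra $A$ is a map $\nu\colon A\to[0,+\infty]$ such that
\[
\nu(gh)=\nu(g)+\nu(h),\qquad \nu(g+h)\ge\min\{\nu(g),\nu(h)\},
\]
$\nu(0)=+\infty$ and $\nu|_{\C^*}=0$. It is a \emph{valuation} if it is finite on $A\setminus\{0\}$. The graded algebra
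\[
\gr_\nu A\coloneqq\bigoplus_{t\ge0}\{\nu\ge t\}/\{\nu>t\}
\]
is a domain. If $\nu(g)<+\infty$, the \emph{initial form} $\bar g$ is the class of $g$ in degree $\nu(g)$.

On $\Oo$ we write $f_*\nu(g)\coloneqq\nu(g\circ f)$ and $\nu(\m)\coloneqq\min_i\nu(z_i)$. We have $\nu\ge\nu(\m)\ord$, and $\nu$ is \emph{centered} if $\nu(\m)>0$. In that case $\nu(g)$ is the limit of the values of $\nu$ on the Taylor polynomials of $g$. Centered semivaluations on $\Oo$ thus correspond to semivaluations on $\C[z]$ that are positive on all $z_i$, and $\gr_\nu\Oo=\gr_\nu\C[z]$.

We need the following form of Abhyankar's inequality.

\begin{Lemma}\label{l:abhyankar}
Let $\nu$ be a centered semivaluation on $\Oo$. Any $n+1$ homogeneous elements of $\gr_\nu\Oo$ are algebraically dependent over $\C$. In particular, any $n+1$ finite values of $\nu$ are linearly dependent over $\mathbb{Q}$.
\end{Lemma}

\begin{proof}
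The part of $\gr_\nu\Oo$ of degree at most $T$ has dimension $O(T^n)$, since $\nu\ge\nu(\m)\ord$. The monomials in $n+1$ algebraically independent homogeneous elements would make this dimension grow at least like $T^{n+1}$. For the last assertion, note that nonzero homogeneous elements with $\mathbb{Q}$-independent degrees are algebraically independent.
\end{proof}

\subsection{Thickening of a semivaluation}

Put $D_\alpha\coloneqq\partial^\alpha/\alpha!$. For a semivaluation $\nu$ on $\Oo$, define
\[
\Theta\nu(g)\coloneqq\min_{\alpha\in\mathbb{Z}^n_{\ge0}}\big\{\nu(D_\alpha g)+|\alpha|\big\}.
\]
This is the familiar operation that replaces a point of a Berkovich space by a polydisc around it (cf.\ \cite{Ber90}).

\begin{Lemma}\label{l:theta}
$\Theta\nu$ is a valuation, it depends monotonically on $\nu$, and:
\begin{enumerate}
\item $\min\{\nu,1\}\le\Theta\nu\le\min\{\nu,\ord\}$;
\item if $\Theta\nu(g)<1$, then $\Theta\nu(g)=\nu(g)$;
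\item $\Theta\nu(D_\alpha g)\ge\Theta\nu(g)-|\alpha|$.
\end{enumerate}
\end{Lemma}

\begin{proof}
If $g\ne0$, some $D_\alpha g$ with $|\alpha|=\ord g$ is a unit. So $\Theta\nu(g)\le\ord g$, and only the finitely many $\alpha$ with $|\alpha|\le\ord g$ matter. Monotonicity, the inequality for sums, (1) and (2) are now clear. Statement (3) holds because $D_\beta D_\alpha$ is a nonzero multiple of $D_{\alpha+\beta}$.

Leibniz's rule gives $\Theta\nu(gh)\ge\Theta\nu(g)+\Theta\nu(h)$. For $g,h\neq0$, let $\alpha$ and $\beta$ be the lexicographically least indices attaining the minima for $g$ and $h$. In the Leibniz expansion of $D_{\alpha+\beta}(gh)$, the term $D_\alpha g\,D_\beta h$ has strictly smaller $\nu$-value than every other term. This gives the reverse inequality.
\end{proof}

\subsection{Tameness}

Let $(\mathfrak{a}_m)_{m\ge1}$ be nonzero ideals of $\C[z]$ with $\mathfrak{a}_m\mathfrak{a}_l\subset\mathfrak{a}_{m+l}$. Their asymptotic multiplier ideals are $\mathfrak{b}_m\coloneqq\mathcal{J}(\mathfrak{a}_{mp}^{1/p})$ for $p$ sufficiently divisible.

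\begin{Lemma}[\cite{ELS01}; see also {\cite[Chapter 11]{Laz04}}]\label{l:ELS}
For all $m,l\ge1$ we have $\mathfrak{a}_{ml}\subset\mathfrak{b}_m^{\,l}$.
\end{Lemma}

The next lemma is the algebraic form of tameness that we use; compare \cite{ELS03}, \cite{BFJ08} and \cite[Theorem 1.11]{BGMY}. Its proof shows that the hypothesis bounds the log discrepancy of $\mu$ by $n$.

\begin{Lemma}\label{l:tame}
Let $\mu$ be a centered valuation on $\Oo$ such that $\mu(\partial g/\partial z_j)\ge\mu(g)-1$ for all $g$ and $j$. For every $\delta\in(0,1)$ there is a finite set $F_\delta$ of nonzero polynomials such that every centered semivaluation $w$ with $w\ge\mu$ on $F_\delta$ satisfies $w\ge(1-\delta)\mu$ on $\Oo$.
\end{Lemma}

\begin{proof}
Put $\mathfrak{a}_m\coloneqq\{P\in\C[z]\colon\mu(P)\ge m\}$. We claim that $\mu(h)\ge m-n$ for all $h\in\mathfrak{b}_m$.

Write $\mathfrak{b}_m=\mathcal{J}(\mathfrak{a}_{mp}^{1/p})$. Take a log resolution $Y\to\C^n$ of $\mathfrak{a}_{mp}$, and let $\xi\in Y$ be the center of $\mu$. Choose \'etale coordinates $y_1,\ldots,y_n$ near $\xi$ in which $\mathfrak{a}_{mp}\mathcal{O}_{Y,\xi}$ is generated by a monomial $\prod y_i^{a_i}$. Then $\mu(y_i)\ge0$ and $\sum a_i\mu(y_i)\ge mp$. Let $J\coloneqq\det(\partial z/\partial y)$. By the definition of multiplier ideals, $hJ$ is divisible by $\prod y_i^{\lfloor a_i/p\rfloor}$ in $\mathcal{O}_{Y,\xi}$. Therefore
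\[
\mu(h)+\mu(J)\ge m-\sum_{i=1}^n\mu(y_i).
\]
The hypothesis on $\mu$ extends to rational functions by the quotient rule, so
\[
-\mu(J)=\mu\big(\det(\partial y/\partial z)\big)\ge\sum_{i=1}^n\mu(y_i)-n.
\]
Adding these inequalities proves the claim.

Fix $m\ge n/\delta$, and let $F_\delta$ be a finite set of nonzero generators of $\mathfrak{b}_m$. If $w\ge\mu$ on $F_\delta$, then $w\ge m-n$ on $\mathfrak{b}_m$. For a nonzero polynomial $P$ and $j\ge1$, Lemma \ref{l:ELS} gives $P^j\in\mathfrak{b}_m^{\,l}$ with $l=\lfloor j\mu(P)/m\rfloor$. Thus $jw(P)\ge l(m-n)$. Letting $j\to+\infty$ gives $w(P)\ge(1-\delta)\mu(P)$. The inequality extends to $\Oo$ through Taylor polynomials.
\end{proof}

\subsection{Quasimonomial approximation}

The valuation in the next lemma is the retraction to a log resolution, as in \cite[Section 4]{JM12} and \cite[Lemma A.1]{BGMY}. We add two estimates for initial forms. If $X\subset\C^M$ is an affine variety and $Q\in\C[X]$, then $\deg Q$ denotes the least degree of a polynomial that restricts to $Q$.

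\begin{Lemma}\label{l:qm}
Let $\nu$ be a centered semivaluation on $\Oo$ with $\nu(\m)<+\infty$. Let $F\subset\Oo$ be finite and let $N>0$. There is a centered quasimonomial valuation $w\le\nu$ with
\begin{equation}\label{eq:F}
w(b)\ge\min\{\nu(b),N\}\qquad\text{for all }b\in F,
\end{equation}
which has the following further property. Put
\[
\mathcal{E}\coloneqq\{g\in\m\colon w(g)=\nu(g)<+\infty\}.
\]
The subalgebra of $\gr_\nu\Oo$ generated by $\{\bar g\colon g\in\mathcal{E}\}$ embeds in $\C[X]$, for some irreducible affine variety $X$, in such a way that:
\begin{enumerate}
\item there is $C_1>0$ with $\deg\bar g\le C_1\nu(g)$ for all $g\in\mathcal{E}$;
\item for every compact set $E\subset X$ and every ball $B'$ centered at $o$, there is $C_2>0$ with
\[
\sup_E|\bar g|\le e^{C_2\nu(g)}\sup_{B'}|g|
\]
for all $g\in\mathcal{E}$ that are holomorphic on $B'$.
\end{enumerate}
\end{Lemma}

\begin{proof}
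\emph{Step 1. Construction of $w$.}

Add $z_1,\ldots,z_n$ to $F$. Then \eqref{eq:F} will give $w(\m)\ge\min\{\nu(\m),N\}$. So we may replace the elements of $F$ by Taylor polynomials of sufficiently high degree, and discard those that are zero.

Let $\pi\colon Y\to\C^n$ be a projective log resolution of the product of the elements of $F$. The semivaluation $\nu$ induces a real valuation on the residue field of the prime ideal $\{P\in\C[z]\colon\nu(P)=+\infty\}$. Choose a closed point of the fiber of $\pi$ over this prime, and extend the valuation to its residue field, which is a finite extension. By properness, the extension has a center $\xi\in\pi^{-1}(o)$. We obtain a semivaluation $\tilde\nu$ on $A\coloneqq\mathcal{O}_{Y,\xi}$ that restricts to $\nu$ on $\C[z]$ and is positive exactly on the maximal ideal of $A$.

Choose $y_1,\ldots,y_r$, part of a regular system of parameters of $A$, such that each $b\in F$ is a unit times a monomial in $y_1,\ldots,y_r$. Put $\alpha_i\coloneqq\min\{\tilde\nu(y_i),N\}>0$. Let $I_t\subset A$ be generated by the monomials $y^\beta$, $\beta\in\mathbb{Z}^r_{\ge0}$, with $\langle\alpha,\beta\rangle\ge t$. The graded ring of this filtration is a polynomial ring over the domain $A/(y_1,\ldots,y_r)$. Hence $w(h)\coloneqq\sup\{t\colon h\in I_t\}$ is a valuation, the monomial valuation with weights $\alpha$. Clearly $w\le\tilde\nu$, and \eqref{eq:F} holds. We restrict $w$ to $\C[z]$ and extend it to $\Oo$.

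\emph{Step 2. The variety $X$.}

On an affine neighborhood $U$ of $\xi$, complete $y_1,\ldots,y_r$ to \'etale coordinates $y_1,\ldots,y_n$. Let $W\subset U\cap\pi^{-1}(o)$ be the closure of $\xi$ in $U$. The degree zero part of $\gr_{\tilde\nu}A$ is $\C(W)$. Let $\eta_i$ be the class of $y_i$ in degree $\alpha_i$, which is zero if $\tilde\nu(y_i)>\alpha_i$. The subalgebra $\C[W][\eta_1,\ldots,\eta_r]$ of $\gr_{\tilde\nu}A$ is a finitely generated domain. It is therefore the coordinate ring of an irreducible closed subvariety $X\subset W\times\C^r$.

We have $\gr_\nu\Oo=\gr_\nu\C[z]\subset\gr_{\tilde\nu}A$. We claim that for $g\in\mathcal{E}$ and $t=\nu(g)$,
\begin{equation}\label{eq:initial}
\bar g=\sum_{\langle\alpha,\beta\rangle=t}\frac{\partial_y^\beta(g\circ\pi)}{\beta!}\bigg|_W\,\eta^\beta\ \in\C[X].
\end{equation}
Each $z_j\circ\pi$ vanishes on $W$. So the coefficient of $\eta^\beta$ depends only on the Taylor polynomial of $g$ of degree $|\beta|$, and we may assume that $g$ is a polynomial. Since $w(g)=t$, we can write $g\circ\pi=\sum_{\langle\alpha,\beta\rangle\ge t}a_\beta y^\beta$ with $a_\beta\in A$. Then
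\[
\bar g=\sum_{\langle\alpha,\beta\rangle=t}a_\beta|_W\,\eta^\beta.
\]
Fix $\beta$ with $\langle\alpha,\beta\rangle=t$. Every other exponent $\beta'$ in the expansion of $g\circ\pi$ has $\beta_i'>\beta_i$ for some $i$. Thus $\partial_y^\beta(g\circ\pi)\equiv\beta!\,a_\beta$ modulo $(y_1,\ldots,y_r)$, which proves \eqref{eq:initial}.

\emph{Step 3. The estimates.}

The indices in \eqref{eq:initial} satisfy $|\beta|\le L\coloneqq t/\min_i\alpha_i$, and there are at most $e^{rL}$ of them.

Fix a closed embedding of $U$ in an affine space. There is $C_0$ such that each $z_j\circ\pi$ has degree at most $C_0$ and each derivation $\partial/\partial y_i$ of $\C[U]$ raises degrees by at most $C_0$. The coefficient of $\eta^\beta$ then has degree at most $2C_0|\beta|$. This gives (1).

The projection of $E$ to $W$ is a compact subset of $\pi^{-1}(o)$. Hence there is $\rho\in(0,1)$ such that each of its points is the center of a polydisc of radius $\rho$, in the coordinates $y$, which $\pi$ maps into $B'$. By Cauchy's inequalities, the coefficient of $\eta^\beta$ is bounded at these points by $\rho^{-|\beta|}\sup_{B'}|g|$. Since the $\eta_i$ are bounded on $E$, statement (2) follows.
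\end{proof}

\subsection{A lower bound for sequences of polynomials}

We use the Bernstein--Walsh inequality on algebraic varieties.

\begin{Lemma}[Sadullaev \cite{Sad83}]\label{l:BW}
Let $X$ be an irreducible complex affine variety. Let $E,E'\subset X$ be compact, and assume that $E'$ has nonempty interior in $X$. Then there is $C>0$ such that
\[
\sup_E|Q|\le e^{C\deg Q}\sup_{E'}|Q|\qquad\text{for all }Q\in\C[X]\setminus\{0\}.
\]
\end{Lemma}

The following consequence plays the role of the compactness argument in the construction of Green functions for homogeneous maps \cite{Sib99}.

\begin{Lemma}\label{l:shift}
Let $X$ be an irreducible affine variety, and let $Q_0,Q_1,\ldots\in\C[X]$ be nonzero. Assume that $\C[Q_0,Q_1,\ldots]$ has an injective $\C$-algebra endomorphism sending $Q_k$ to $Q_{k+1}$ for all $k$. Then there are a compact set $E\subset X$ and $C>0$ such that
\[
\log\sup_E|Q_k|\ge-C\Big(1+\sum_{j<k}\deg Q_j\Big)\qquad\text{for all }k\ge0.
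\]
\end{Lemma}

\begin{proof}
The field $K\coloneqq\C(Q_0,Q_1,\ldots)$ embeds in $\C(X)$ in two ways, by the given endomorphism and by inclusion. Form $\C(X)\otimes_K\C(X)$ with respect to these two embeddings, and take its quotient by a maximal ideal. We get two $\C$-embeddings $i_1,i_2$ of $\C(X)$ in one field, with $i_1(Q_{k+1})=i_2(Q_k)$ for all $k$.

The algebra generated by $i_1(\C[X])$ and $i_2(\C[X])$ is the coordinate ring of an irreducible affine variety $X'$. It comes with dominant morphisms $p_1,p_2\colon X'\to X$ such that
\[
Q_{k+1}\circ p_1=Q_k\circ p_2\qquad\text{for all }k.
\]
By generic smoothness, there is a compact set $\Omega\subset X'$ such that $E\coloneqq p_1(\Omega)$ and $E'\coloneqq p_2(\Omega)$ both have nonempty interior. Lemma \ref{l:BW} gives
\[
\sup_E|Q_{k+1}|=\sup_{E'}|Q_k|\ge e^{-C\deg Q_k}\sup_E|Q_k|.
\]
Since $\sup_E|Q_0|>0$, the lemma follows by induction.
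\end{proof}

\subsection{A subinvariant valuation}

We now construct the valuation that supplies the one-sided inequalities.

\begin{Proposition}\label{p:mu}
We have $c<+\infty$, and there is a valuation $\mu$ on $\Oo$ such that:
\begin{enumerate}
\item $c^{1-n}\ord\le\mu\le\ord$;
\item $f_*\mu\ge c\mu$;
\item $\mu(D_\alpha g)\ge\mu(g)-|\alpha|$ for all $g$ and $\alpha$.
\end{enumerate}
\end{Proposition}

\begin{proof}
\emph{Step 1. A monotone iteration.}

For $1<\lambda<c$, define
\[
\mu_{\lambda,0}\coloneqq\ord,\qquad\mu_{\lambda,j+1}\coloneqq\Theta\big(\lambda^{-1}f_*\mu_{\lambda,j}\big).
\]
By Lemma \ref{l:theta} we have $\mu_{\lambda,1}\le\mu_{\lambda,0}$, so by induction $\mu_{\lambda,j}$ is nonincreasing in $j$. It is also nonincreasing in $\lambda$. The limit $\mu_\lambda\coloneqq\lim_j\mu_{\lambda,j}$ is a valuation. For each $g\neq0$ the minimum defining $\Theta$ is over a fixed finite set, so
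\begin{equation}\label{eq:fixed}
\mu_\lambda=\Theta\big(\lambda^{-1}f_*\mu_\lambda\big).
\end{equation}
In particular $\mu_\lambda\le\ord$, $f_*\mu_\lambda\ge\lambda\mu_\lambda$, and $\mu_\lambda$ satisfies (3).

\emph{Step 2. $\mu_\lambda$ is centered.}

Choose $m$ with $c(f^m)\ge\lambda^m$. We prove by induction on $j$ that
\begin{equation}\label{eq:barrier}
\mu_{\lambda,j}(z_i\circ f^k)\ge\lambda^{k+1-m}\qquad\text{for }1\le i\le n,\quad 0\le k\le m-1.
\end{equation}
The right side is at most $1$, so this holds for $j=0$. If it holds for $j$, then it also holds with $k=m$, because
\[
\mu_{\lambda,j}(z_i\circ f^m)\ge c(f^m)\,\mu_{\lambda,j}(\m)\ge\lambda^m\lambda^{1-m}.
\]
Thus $\lambda^{-1}f_*\mu_{\lambda,j}$ satisfies the inequalities \eqref{eq:barrier}. By Lemma \ref{l:theta}(1), so does $\mu_{\lambda,j+1}$. Hence $\mu_\lambda(\m)\ge\lambda^{1-m}>0$.

\emph{Step 3. A lower bound uniform in $\lambda$.}

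Assume that $\lambda$ is transcendental. We claim that $\mu_\lambda(\m)\ge\lambda^{1-n}$. Otherwise $a\coloneqq\mu_\lambda(z_i)$ lies in $(0,\lambda^{1-n})$ for some $i$. Suppose that $\mu_\lambda(z_i\circ f^k)=\lambda^ka$ for some $k\le n-1$. This value is less than $1$, so \eqref{eq:fixed} and Lemma \ref{l:theta}(2) give $\mu_\lambda(z_i\circ f^{k+1})=\lambda^{k+1}a$. Therefore $\mu_\lambda$ takes the $\mathbb{Q}$-independent values $a,\lambda a,\ldots,\lambda^na$, contradicting Lemma \ref{l:abhyankar}. (Abhyankar's inequality is used in a similar way in \cite{DF21}.)

The claim gives
\[
\ord(z_i\circ f^n)\ge\mu_\lambda(z_i\circ f^n)\ge\lambda^n\mu_\lambda(\m)\ge\lambda
\]
for all $i$ and all transcendental $\lambda\in(1,c)$. So $c\le c(f^n)<+\infty$. Finally, let $\lambda$ increase to $c$ through transcendental numbers. The valuations $\mu_\lambda$ decrease to a valuation $\mu$ satisfying (1), (2) and (3).
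\end{proof}

\section{Proofs of Theorem \ref{thm:interpolation} and Corollary \ref{c:area}}

Let $\mu$ be as in Proposition \ref{p:mu}. The sequence $c^{-k}f^k_*\mu$ is nondecreasing. Its limit $\nu$ is a centered semivaluation with
\begin{equation}\label{eq:eigen}
\nu\ge\mu,\qquad f_*\nu=c\nu.
\end{equation}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:interpolation}}]
By Proposition \ref{p:mu}(1), statement (1) is equivalent to $\nu(g)<+\infty$. The set $\{\nu=+\infty\}$ is a prime ideal. It is not $\m$, since
\[
\nu(\m)=\lim_k\min_i c^{-k}\mu(z_i\circ f^k)\le\sup_k c^{-k}c(f^k)\le1.
\]

Statement (2) implies (1) because $w\ge w(\m)\ord$. Statement (3) implies (1) by the Schwarz lemma. Indeed, if $|g|\le M$ on a small ball $2B'$, then $\sup_{B'}|g\circ f^k|\le M2^{-\ord(g\circ f^k)}$.

From now on we assume that $\nu(g)<+\infty$, and we prove (2) and (3).

\emph{Step 1. Finitely many inequalities force the next equality.}

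By Lemma \ref{l:abhyankar}, we can choose $h_0=g,h_1,\ldots,h_s\in\m$, with finite $\nu$-values, such that every homogeneous element of $\gr_\nu\Oo$ is algebraic over $\C[\bar h_0,\ldots,\bar h_s]$. Write $h=(h_0,\ldots,h_s)$.

For each $i$, the initial form of $h_i\circ f$ has degree $c\nu(h_i)$ and satisfies a nontrivial equation over this algebra. Taking a homogeneous component, we may write the equation as
\[
\sum_{j=0}^{d_i}q_{ij}(\bar h)\,\big(\overline{h_i\circ f}\big)^j=0,\qquad q_{id_i}(\bar h)\ne0,\quad d_i\ge1.
\]
Here $q_{ij}$ is zero or a weighted homogeneous polynomial of degree $m_i-jc\nu(h_i)$, for the weights $\nu(h_0),\ldots,\nu(h_s)$ and some real number $m_i$. Put
\[
e_i\coloneqq\sum_{j=0}^{d_i}q_{ij}(h)\,(h_i\circ f)^j\in\Oo,
\]
so that $\nu(e_i)>m_i$.

\smallskip
\noindent\emph{Claim.} Let $v\le\nu$ be a semivaluation such that $v(h_i)=\nu(h_i)$ and $v(e_i)>m_i$ for all $i$. Then $v(h_i\circ f)=c\nu(h_i)$ for all $i$.
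\smallskip

Indeed, $v(q_{ij}(h))\ge m_i-jc\nu(h_i)$ for all $j$. Equality holds for $j=d_i$, because $v\le\nu$ and $q_{id_i}(\bar h)\ne0$. Write $v(h_i\circ f)=c\nu(h_i)-\epsilon$, where $\epsilon\ge0$ by \eqref{eq:eigen}. The $j$-th term of $e_i$ has $v$-value at least $m_i-j\epsilon$, with equality for $j=d_i$. If $\epsilon>0$, it follows that $v(e_i)=m_i-d_i\epsilon<m_i$, a contradiction. The claim is proved.

\emph{Step 2. Proof of statement (2).}

By the definition of $\nu$, there are $k_0\ge1$ and $\delta\in(0,1)$ such that
\begin{equation}\label{eq:k0}
(1-\delta)c^{-k}\mu(e_i\circ f^k)>m_i\qquad\text{for all }i\text{ and all }k\ge k_0.
\end{equation}
Let $F_\delta$ be given by Lemma \ref{l:tame}, and put
\[
F\coloneqq F_\delta\cup\{h_0,\ldots,h_s\}\cup\{e_i\circ f^k\colon 0\le i\le s,\ 0\le k<k_0\}.
\]
Choose $N$ larger than all the numbers $\nu(h_i)$, $c^{k_0}m_i$ and $\mu(b)$ with $b\in F_\delta$. Let $w\le\nu$ be the quasimonomial valuation that Lemma \ref{l:qm} associates with $\nu$, $F$ and $N$. By \eqref{eq:F} and \eqref{eq:eigen}, we have $w(h_i)=\nu(h_i)$ for all $i$, and $w\ge\mu$ on $F_\delta$. Lemma \ref{l:tame} then gives $w\ge(1-\delta)\mu$.

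Put $w_k\coloneqq c^{-k}f^k_*w$. By \eqref{eq:eigen}, $w_k\le\nu$. Moreover,
\[
w_k(e_i)>m_i\qquad\text{for all }i\text{ and all }k\ge0.
\]
For $k\ge k_0$ this follows from \eqref{eq:k0}. For $k<k_0$ it follows from \eqref{eq:F}, since both $\nu(e_i\circ f^k)=c^k\nu(e_i)$ and $N$ exceed $c^km_i$.

If $w_k(h_i)=\nu(h_i)$ for all $i$, then the Claim applies to $v=w_k$ and gives
\[
w_{k+1}(h_i)=c^{-1}w_k(h_i\circ f)=\nu(h_i)\qquad\text{for all }i.
\]
By induction this holds for every $k$. Taking $i=0$, we obtain
\begin{equation}\label{eq:interp}
w(g\circ f^k)=c^k\nu(g)=\nu(g\circ f^k)\qquad\text{for all }k\ge0.
\end{equation}
This is statement (2).

\emph{Step 3. Proof of statement (3).}

By \eqref{eq:interp}, all the germs $g\circ f^k$ belong to the set $\mathcal{E}$ of Lemma \ref{l:qm}. Their initial forms $Q_k\coloneqq\overline{g\circ f^k}$ are thus nonzero regular functions on one irreducible affine variety $X$, and
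\[
\deg Q_k\le C_1\nu(g)c^k.
\]
Since $f_*\nu=c\nu$, composition with $f$ induces a $\C$-algebra endomorphism of $\gr_\nu\Oo$. It maps the piece of degree $t$ injectively into the piece of degree $ct$, so it is injective. It sends $Q_k$ to $Q_{k+1}$. As $c>1$, Lemma \ref{l:shift} gives a compact set $E\subset X$ and $C_3>0$ such that
\[
\sup_E|Q_k|\ge e^{-C_3c^k}\qquad\text{for all }k\ge0.
\]
Let $B'\subset B$ be a ball centered at $o$ on which $g$ is holomorphic. Since $f(B')\subset B'$, every $g\circ f^k$ is holomorphic on $B'$. Lemma \ref{l:qm}(2) yields
\[
\sup_{B'}|g\circ f^k|\ge e^{-C_2\nu(g)c^k}\sup_E|Q_k|\ge e^{-(C_2\nu(g)+C_3)c^k}.
\]
This proves (3) and completes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{c:area}}]
The plurisubharmonic functions $c^{-k}\log|g\circ f^k|$ are uniformly bounded above on $B'$. By Theorem \ref{thm:interpolation}(3), applied to a smaller ball, no subsequence tends to $-\infty$ locally uniformly. Hence the sequence is relatively compact in $L^1_{\mathrm{loc}}(B')$ (see \cite[Theorem 4.1.9]{Hor}). The area bound follows from the Poincar\'e--Lelong formula. Finally,
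\[
\ord(g\circ f^k)\ge\mu(g\circ f^k)\ge c^k\mu(g)\ge c^{k+1-n}.\qedhere
\]
\end{proof}

\section{Proofs of Theorem \ref{thm:green} and its corollaries}

The weight $\varphi$ is built from $\mu$ by a variant of the envelope used in \cite[Section 4]{BGMY}.

\begin{proof}[\textbf{Proof of Theorem \ref{thm:green}}]
Finiteness of $c$ is part of Proposition \ref{p:mu}. Let $\mathcal{F}$ be the set of holomorphic functions $g\not\equiv0$ on $B$ with $g(o)=0$ and $|g|\le1$. Define
\[
\psi\coloneqq\sup_{g\in\mathcal{F}}\frac{\log|g|}{\mu(g)},\qquad\varphi\coloneqq\psi^*.
\]

\emph{Step 1. Comparison with $\log|z|$.}

For $g\in\mathcal{F}$, the Schwarz lemma gives $|g(z)|\le|z|^{\ord g}\le|z|^{\mu(g)}$. Thus $\psi\le\log|z|$, so $\varphi$ is plurisubharmonic and $\varphi\le\log|z|$.

Given $p\in B\setminus\{o\}$, let $\ell$ be the linear form of norm one with $\ell(p)=|p|$. Then $\ell\in\mathcal{F}$ and $\mu(\ell)\ge c^{1-n}$. Hence $\varphi(p)\ge\psi(p)\ge c^{n-1}\log|p|$.

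\emph{Step 2. The inequality $\varphi\circ f\le c\varphi$.}

Both sides are $-\infty$ at $o$. Let $p\ne o$ and $\ell$ be as above, and fix an integer $N\ge c^n$. For $\zeta\in\C^n$ with $|\zeta|\le|p|^N/2$, put
\[
h(z)\coloneqq\big(\ell(z)/\ell(p)\big)^N\zeta,\qquad\tilde f\coloneqq f+h.
\]
Then $\tilde f(B)\subset B$, $\tilde f(o)=o$ and $\tilde f(p)=f(p)+\zeta$. Each component of $h$ has $\mu$-value at least $Nc^{1-n}\ge c$.

Let $g\in\mathcal{F}$. For every $d$, Taylor's formula gives
\[
g\circ\tilde f\equiv\sum_{|\alpha|\le d}(D_\alpha g\circ f)\,h^\alpha\pmod{\m^{d+1}}.
\]
By Proposition \ref{p:mu}, each term has $\mu$-value at least $c(\mu(g)-|\alpha|)+c|\alpha|=c\mu(g)$. Taking $d$ large, we get $\mu(g\circ\tilde f)\ge c\mu(g)$. The function $g\circ\tilde f$ is zero or belongs to $\mathcal{F}$, and $\psi\le0$. Therefore
\[
\log|g(f(p)+\zeta)|\le c\mu(g)\psi(p).
\]
Taking the supremum over $g$ shows that $\psi\le c\psi(p)$ on a neighborhood of $f(p)$. Thus $\varphi(f(p))\le c\psi(p)\le c\varphi(p)$, and statement (1) is proved.

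\emph{Step 3. The limit is not identically $-\infty$.}

By Step 2, the plurisubharmonic functions $\varphi_k\coloneqq c^{-k}\varphi\circ f^k$ decrease to a function $G$. The identity $\varphi_k\circ f=c\varphi_{k+1}$ gives $G\circ f=cG$.

By Theorem \ref{thm:interpolation}, there are a coordinate $z_i$, a ball $B'\Subset B$ and $C>0$ such that $\sup_{B'}|z_i\circ f^k|\ge e^{-Cc^k}$ for all $k$. By Step 1, the sets
\[
\{z\in\overline{B'}\colon\varphi_k(z)\ge-Cc^{n-1}\}
\]
are nonempty. They are compact and decrease with $k$, so they have a common point. At that point $G\ge-Cc^{n-1}$. Hence $G\not\equiv-\infty$, and $G$ is plurisubharmonic.
\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{c:orbits}}]
Apply the bounds of Theorem \ref{thm:green}(1) at the point $f^k(z)$. We get
\[
G(z)\le\varphi_k(z)\le c^{-k}\log|f^k(z)|\le c^{1-n}\varphi_k(z)\le c^{1-n}\log|z|.
\]
All the assertions follow, since $\varphi_k$ decreases to $G$.
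\end{proof}

\begin{proof}[\textbf{Proof of Corollary \ref{c:canonical}}]
Put $H\coloneqq\limsup_k c^{-k}\log|f^k|$. Then $H\circ f=cH$, and $G\le H\le c^{1-n}G$ by Corollary \ref{c:orbits}. So $G_f=H^*$ is plurisubharmonic, equals $H$ almost everywhere, and satisfies the same bounds.

Since $f$ is dominant, preimages under $f$ of null sets are null. The plurisubharmonic functions $G_f\circ f$ and $cG_f$ therefore agree almost everywhere, and hence everywhere. A change of coordinates alters $\log|z|$ by a bounded function near $o$, so it does not alter the germ of $H$. This proves (1).

For (2), we have $u\le\tau\log|z|+C$ on a small ball centered at $o$, and $f$ maps this ball into itself. On this ball,
\[
\lambda^ku\le u\circ f^k\le\tau\log|f^k|+C\le\tau c^{k+1-n}\log|z|+C.
\]
Evaluating at a point where $u$ is finite and letting $k\to+\infty$ gives $\lambda\ge c$. If $\lambda=c$, divide the first two inequalities by $c^k$ and let $k\to+\infty$. This gives $u\le\tau H\le\tau G_f$.
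\end{proof}

\end{document}
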